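\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbb K}
\newcommand{\x}{\mathbf x}
\newcommand{\y}{\mathbf y}
\newcommand{\z}{\mathbf z}
\newcommand{\bb}{\mathbf b}
\newcommand{\ee}{\mathbf e}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\cF}{\mathcal F}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\title{Spherical colorings are optimal in high-dimensional\\ Euclidean Ramsey theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

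\begin{abstract}
For finite point sets $X_1,\dots,X_r$ we write $\R^n\to(X_1,\dots,X_r)$ if every $r$-coloring of $\R^n$ has, for some $i$, an isometric copy of $X_i$ in color $i$. A coloring is spherical if the color of a point depends only on its distance from the origin. We prove that if the sets have algebraic distances and the relation fails in every dimension, then a spherical coloring witnesses the failure. Thus, for any fixed number of colors, the high-dimensional problem is equivalent to a coloring problem on the real line. The same holds for arbitrary finite sets once $\sum x_i^2$ is replaced by the tensor $\sum x_i\otimes x_i$. As applications, we find the exact number of colors needed in high dimensions to avoid three or four equally spaced collinear points, or any non-rectangular parallelogram. The main tool is a Euclidean counterpart of the Cube Layered Lemma of Alm\'asi, Axenovich, and Sagdeev.
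\end{abstract}

\section{Introduction}

Euclidean Ramsey theory, founded by Erd\H os, Graham, Montgomery, Rothschild, Spencer, and Straus \cite{EGMRSS}, asks which point sets appear in every coloring of a Euclidean space. In this paper, the number of colors is fixed and the dimension is large. A \emph{configuration} is a finite subset of a Euclidean space, and a \emph{copy} always means an isometric copy. We write $\R^n\to(X_1,\dots,X_r)$ if every coloring $c:\R^n\to[r]=\{1,\dots,r\}$ has, for some $i$, a copy of $X_i$ in color $i$. A coloring with no such copy \emph{avoids} $(X_1,\dots,X_r)$. Let $\chi(\R^n,X)$ be the least number of colors in a coloring of $\R^n$ with no monochromatic copy of $X$. Let $\ell_m$ consist of $m$ collinear points with consecutive distances one.

The standard way to avoid configurations in all dimensions at once is to use a \emph{spherical coloring}, one of the form $c(\x)=f(\|\x\|^2)$. Such colorings were used in \cite{EGMRSS} to prove that
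\begin{equation}\label{eq:classical}
\chi(\R^n,\ell_3)\le4,\qquad \chi(\R^n,\ell_4)\le3,\qquad \chi(\R^n,\ell_6)\le2
\end{equation}
for all $n$, and that $\chi(\R^n,X)$ is bounded whenever $X$ lies on no sphere. They are also behind the bounds for asymmetric problems due to Conlon and Wu \cite{CW}, F\"uhrer and T\'oth \cite{FT}, and Currier, Moore, and Yip \cite{CMY2}. Our main result shows that no other construction can do better.

\begin{Theorem}\label{spherical}
Let $X_1,\dots,X_r$ be configurations in which all distances are algebraic numbers. Then $\R^n\not\to(X_1,\dots,X_r)$ for every $n$ if and only if there is a function $f:\R\to[r]$ such that the coloring $f(\|\x\|^2)$ of $\R^n$ avoids $(X_1,\dots,X_r)$ for every $n$.
\end{Theorem}

So, to prove a positive statement in high dimensions, it is enough to rule out colorings of the real line. Our second result illustrates this. In particular, the first two bounds in \eqref{eq:classical} are sharp.

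\begin{Theorem}\label{exact}
\begin{enumerate}
\item[(1)] For all sufficiently large $n$, we have $\R^n\to(\ell_4,\ell_6)$, and hence $\chi(\R^n,\ell_4)=3$.
\item[(2)] Let $X$ be $\ell_3$ or the vertex set of a parallelogram that is not a rectangle. Then $\chi(\R^n,X)=4$ for all sufficiently large $n$.
\end{enumerate}
\end{Theorem}

Positive results for lines in specific small dimensions were obtained by Currier, Moore, and Yip \cite{CMY1} and by Hoff, Hu, and Liu \cite{HHL}. The statements about lines in Theorem~\ref{exact} may overlap with the latter work.

Both theorems follow from a more general one, suggested by the Cube Layered Lemma of Alm\'asi, Axenovich, and Sagdeev \cite{AAS}. The binary case of that lemma finds, in any $r$-coloring of a large hypercube, a subcube $\{0,1\}^d$ with all vertex layers monochromatic. These layers are the intersections of $\{0,1\}^d$ with the spheres centered at the origin. Over a larger alphabet, the lemma only equates the colors of words that agree after one fixed letter is deleted. We show that in Euclidean space the stronger, binary form of the conclusion extends to every finite set.

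Let $\A$ be the field of real algebraic numbers. For $\x=(x_1,\dots,x_d)\in\R^d$, let
\[
T(\x)=x_1\otimes x_1+\dots+x_d\otimes x_d\in\R\otimes_\A\R .
\]
The \emph{layers} of a set $Y\subseteq\R^d$ are the classes of points of $Y$ with the same value of $T$. If $\x\in\A^d$, then $T(\x)=\|\x\|^2(1\otimes1)$. Hence the layers of a set with algebraic coordinates are its intersections with the spheres centered at the origin.

\begin{Theorem}\label{layered}
For every finite $Y\subset\R^d$ and every $r\in\N$, there is $n\in\N$ such that every $r$-coloring of $\R^n$ admits an isometric embedding $Y\to\R^n$ under which each layer of $Y$ is monochromatic.
\end{Theorem}

This gives a version of Theorem~\ref{spherical} with no assumption on the distances.

\begin{Corollary}\label{tensor}
Let $X_1,\dots,X_r$ be any configurations. Then $\R^n\not\to(X_1,\dots,X_r)$ for every $n$ if and only if there is $F:\R\otimes_\A\R\to[r]$ such that the coloring $F(T(\x))$ of $\R^n$ avoids $(X_1,\dots,X_r)$ for every $n$.
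\end{Corollary}

The closest earlier results concern \emph{Ramsey sets}, that is, configurations $X$ with $\chi(\R^n,X)\to\infty$. Frankl and R\"odl \cite{FR} proved that simplices are Ramsey. K\v r\'i\v z \cite{Kriz} proved the analogue of Theorem~\ref{layered} for the orbits of a solvable group of symmetries of $Y$. Recently, P\'alv\"olgyi found a subset of a sphere that is not Ramsey, and OpenAI \cite{OAI} announced a characterization of Ramsey sets by a tensor condition; see Axenovich, Liu, and Sagdeev \cite[Section~1.4]{ALS} for both. Since a spherical coloring cannot avoid a subset of a sphere, P\'alv\"olgyi's example shows that Theorem~\ref{spherical} needs an assumption on the distances.

We know \cite{OAI} through the account in \cite{ALS}. We claim no priority for the one-layer case of Theorem~\ref{layered}, or for the devices that our proof needs already in that case: a group of ultrafilters, subdivided paths and their commutators, and the Hales--Jewett theorem as a way to control the scale. Our contribution is to treat all layers simultaneously. This is what gives information about a fixed number of colors and about sets that are not Ramsey.

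Section~\ref{sec:prelim} lists the standard tools and sets up a group in which isometric embeddings can be multiplied and inverted. Section~\ref{sec:balance} proves the Balancing Lemma, which solves the problem in this group with little use of inverses. We remove the inverses and prove Theorem~\ref{layered} in Section~\ref{sec:layered}. The other results are derived in Section~\ref{sec:proofs}, and Section~\ref{sec:conclusions} contains remarks and open questions.

\section{Preliminaries}\label{sec:prelim}

Besides the Hahn--Banach theorem and the existence of a translation-invariant mean on the bounded functions on $\R$, we use the following standard facts.

\begin{enumerate}
\item[(F1)] \emph{The Hales--Jewett theorem} \cite{HJ}. For a finite set $Y$ and $s\in\N$, there is $N$ such that every $s$-coloring of $Y^N$ has a monochromatic line. A \emph{line} is a family $\omega(\z)$, $\z\in Y$, where $\omega(\z)$ equals $\z$ on a non-empty set $J\subseteq[N]$ of positions and does not depend on $\z$ in the other positions.

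\item[(F2)] \emph{Ultrafilters} \cite[Chapters 1--4]{HS}. Every semigroup $S$ is a dense subsemigroup of a compact Hausdorff semigroup $\beta S$ with the following properties. Every finite coloring of $S$ extends continuously to $\beta S$. The maps $q\mapsto qq'$ and $q\mapsto wq$ are continuous for $q'\in\beta S$ and $w\in S$. There is an idempotent $p$ such that $p(\beta S)p$ is a group.

\item[(F3)] \emph{Polynomial functions} \cite[Chapter 15]{Kuczma}. Suppose that all $k$-fold differences $\Delta_{h_1}\cdots\Delta_{h_k}f$ of a function $f:\R^m\to\R$ vanish. Then $f(x)=\sum_{j<k}f_j(x,\dots,x)$, where $f_j$ is a uniquely determined symmetric $\Q$-multilinear function of $j$ variables. If $f$ is also bounded on a ball, then it is an ordinary polynomial.

\item[(F4)] \emph{Commutators} \cite[Chapter 5]{Robinson}. For a group $G$, let $\gamma_1G=G$ and $\gamma_{j+1}G=[\gamma_jG,G]$. The group $\gamma_jG$ is generated by the iterated commutators $[f_1,\dots,f_j]$. Modulo $\gamma_{j+1}G$, such a commutator is central and is multiplicative in each argument. Subgroups of finitely generated nilpotent groups are finitely generated.
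\end{enumerate}

Until the end of Section~\ref{sec:layered}, fix a set $Y\subset\R^d$ of size $k\ge2$ and let $K=2^k$. Write $\y\sim\z$ if $\y,\z\in Y$ lie in the same layer. We identify the affine function $\lambda(\y)=a+\langle\bb,\y\rangle$ with the pair $(a,\bb)\in\R\times\R^d$. A map $\y\mapsto(\lambda_1(\y),\dots,\lambda_n(\y))$ is isometric if $\sum\bb_i\bb_i^\top=I$. We regard such a map as a word with letters $\lambda_i$, and place these words in a group.

Let $\cF$ be the free group on the symbols $\widehat a$, $a\in\R\setminus\{0\}$, and put $\widehat0=1$. Let $\Gamma$ be the direct product of $\cF^Y$ and the additive group of real symmetric $d\times d$ matrices. An element $g\in\Gamma$ has \emph{values} $g(\y)\in\cF$ for $\y\in Y$, a \emph{matrix} $\sigma(g)$, and a \emph{cost} $t(g)=\tr\sigma(g)$. For $\lambda=(a,\bb)$, define $g_\lambda\in\Gamma$ by
\[
g_\lambda(\y)=\widehat{\lambda(\y)},\qquad \sigma(g_\lambda)=\bb\bb^\top .
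\]
We identify $f\in\cF$ with the \emph{constant} element of $\Gamma$ that has all values $f$ and matrix zero. An element of $\Gamma$ is \emph{positive} if it is a product of constants and elements $g_\lambda$. The positive elements form a monoid $P$, and their matrices are positive semidefinite. For $g\in\Gamma$, let
\[
\delta(g)=\inf t(A),\qquad |g|=\inf\big(t(A)+t(B)\big),
\]
where both infima are over all representations $g=A^{-1}B$ with $A,B\in P$, and $\inf\varnothing=\infty$. Thus $\delta(g)$ measures how far $g$ is from being positive. Note that $\delta(g)\le|g|=|g^{-1}|=2\delta(g)+t(g)$, and that $\delta(gB)\le\delta(g)$ for $B\in P$.

The recursion in the next lemma is the one in Mal'cev's semigroup identities for nilpotent groups \cite{Malcev}.

\begin{Lemma}\label{multiple}
For any $A,B\in P$ there are $A',B'\in P$ such that $A'A=B'B$ and $t(A'A)=\frac K2(t(A)+t(B))$. Consequently, for all $g,h\in\Gamma$,
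\begin{equation}\label{eq:triangle}
|gh|\le K(|g|+|h|)\qquad\text{and}\qquad\delta(gh)\le K(|g|+\delta(h)).
\end{equation}
\end{Lemma}

\begin{proof}
List $Y$ as $\y_1,\dots,\y_k$. Let $A_0=A$, $B_0=B$, and for $i\in[k]$ let
\[
A_i=B_{i-1}f_iA_{i-1},\qquad B_i=A_{i-1}f_iB_{i-1},
\]
where $f_i$ is the constant $A_{i-1}(\y_i)^{-1}$. Then $A_i$ and $B_i$ agree at $\y_i$, and also wherever $A_{i-1}$ and $B_{i-1}$ agree. Both have matrix $2^{i-1}(\sigma(A)+\sigma(B))$. So $A_k=B_k$, and this element lies in $PA\cap PB$.

Now let $g=A^{-1}B$ and $h=C^{-1}D$ with $A,B,C,D\in P$. Choose $B',C'$ as above with $B'B=C'C$. Then $gh=(B'A)^{-1}(C'D)$, and $t(B')+t(C')\le K(t(B)+t(C))$. This proves the first inequality. The second follows from $\delta(gh)\le|gC^{-1}|\le K(|g|+t(C))$.
\end{proof}

Next we show that long commutators cost nothing.

\begin{Lemma}\label{null}
If $\sigma(g)=0$ and all values of $g$ lie in $\gamma_k\cF$, then $|g|=0$.
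\end{Lemma}

\begin{proof}
Let $\y,\z\in Y$ be distinct. We claim that for every $f\in\cF$ there are elements $h$ with $h(\y)=f$, $h(\z)=1$, and $|h|$ arbitrarily small. By \eqref{eq:triangle}, it is enough to consider $f=\widehat a$. Take an affine function $\lambda$ with $\lambda(\y)=1$ and $\lambda(\z)=0$. For $s\in\N$, let $a_i=ia/s$, $\lambda_i=a_i+(a/s)\lambda$, and
\[
h=\big(\widehat{a_0}^{\,-1}g_{\lambda_0}\big)\big(\widehat{a_1}^{\,-1}g_{\lambda_1}\big)\cdots\big(\widehat{a_{s-1}}^{\,-1}g_{\lambda_{s-1}}\big).
\]
Each bracket has value $1$ at $\z$, while at $\y$ the product telescopes to $\widehat a$. Moreover, $h\in P$ and $t(h)=O(1/s)$. This proves the claim.

Fix $\y\in Y$ and $f_1,\dots,f_k\in\cF$. List $Y\setminus\{\y\}$ as $\z_1,\dots,\z_k$, with one repetition. Choose $h_i$ with $h_i(\y)=f_i$, $h_i(\z_i)=1$, and $|h_i|<\eps$. The commutator $e=[h_1,\dots,h_k]$ has value $[f_1,\dots,f_k]$ at $\y$, value $1$ elsewhere, and matrix zero. So $e$ does not depend on $\eps$, and \eqref{eq:triangle} gives $|e|=0$. By (F4), $g$ is a product of such elements and their inverses, so $|g|=0$.
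\end{proof}

Inequality \eqref{eq:triangle} is too weak to handle powers. The following lemma does this, and its point is that $C$ does not depend on $M$.

\begin{Lemma}\label{powers}
There are constants $C=C(k)$ and $C_M=C_M(k)$, $M\in\N$, such that every $g\in\Gamma$ with $t(g)\ge0$ satisfies $\delta(g^M)\le C\,t(g)+C_M\,\delta(g)$.
\end{Lemma}

\begin{proof}
Let $G$ be the free group on $u,v$, and let $H$ be the normal closure of $v$ in $G/\gamma_kG$. The group $H$ is generated by the elements $v_i=u^ivu^{-i}$, $i\in\Z$. By (F4), finitely many of them suffice, and we fix such a finite set.

There is $L$ such that every element of $H$ is a product of $L$ powers of these generators. This follows by induction on the nilpotency class $j$. Indeed, $\gamma_jH$ is central and is generated by the finitely many commutators $[v_{i_1},\dots,v_{i_j}]$, and the $s$th power of such a commutator is $[v_{i_1}^s,v_{i_2},\dots,v_{i_j}]$.

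Apply this to $(v^{-1}u)^Mu^{-M}\in H$. Given $g=A^{-1}B$ with $A,B\in P$, substitute $v=A$ and $u=B$. We obtain
\[
g^M=e\,e_1\cdots e_L\,B^M,
\]
where $e\in\gamma_k\Gamma$ and each of $e_1,\dots,e_L$ has the form $B^iA^sB^{-i}$. Here $L$ and $|i|$ are bounded in terms of $k$, and $|s|$ is bounded in terms of $k$ and $M$. By Lemma~\ref{null}, $|e|=0$. So \eqref{eq:triangle} gives
\[
\delta(g^M)\le|e\,e_1\cdots e_L|\le C\,t(B)+C'_M\,t(A)
\]
for suitable constants. Substitute $t(B)=t(g)+t(A)$ and take the infimum over $A$.
\end{proof}

\section{Balancing Lemma}\label{sec:balance}

Call $g\in\Gamma$ \emph{balanced} if $g(\y)=g(\z)$ whenever $\y\sim\z$. A positive balanced element with matrix $I$ would quickly give Theorem~\ref{layered}. We construct a balanced element that is nearly positive.

\begin{Lemma}[Balancing Lemma]\label{balance}
For all $\rho,\eps>0$ there is a balanced $\kappa\in\Gamma$ with $\sigma(\kappa)=\rho I$ and $\delta(\kappa)<\eps$.
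\end{Lemma}

We first prove a commutative version. A \emph{weight} is a finitely supported real function $\mu$ on the set of affine functions $\lambda=(a,\bb)$. For $\y\in Y$ and $s\in\R$, let $\mu_\y(s)$ be the sum of $\mu(\lambda)$ over all $\lambda$ with $\lambda(\y)=s$. We call $\mu$ \emph{balanced} if $\mu_\y=\mu_\z$ whenever $\y\sim\z$. Put
\[
\sigma(\mu)=\sum_\lambda\mu(\lambda)\bb\bb^\top,\qquad t(\mu)=\tr\sigma(\mu),\qquad t_-(\mu)=\sum_\lambda\max\{-\mu(\lambda),0\}\,\|\bb\|^2 .
\]
Let $\cB$ be the vector space of balanced weights $\mu$ with $\sigma(\mu)\in\R I$.

\begin{Lemma}\label{commutative}
For every $\eps>0$ there is an integer-valued $\mu\in\cB$ with $t_-(\mu)<\eps\,t(\mu)$.
\end{Lemma}

\begin{proof}
We first find a real-valued $\mu$. Assume for contradiction that $\eps t\le t_-$ on $\cB$.

\medskip\noindent\textbf{Step 1: a functional equation.}
The functional $t_-$ is sublinear. By the Hahn--Banach theorem, there is a linear functional $\Lambda\le t_-$ on the space of all weights that equals $\eps t$ on $\cB$. Write $\Lambda(\mu)=-\eps\sum\mu(a,\bb)\Theta(a,\bb)$. Testing $\Lambda\le t_-$ on weights with a single non-zero value $\pm1$, we get $0\le\Theta(a,\bb)\le\|\bb\|^2/\eps$.

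Let $Q(\bb)$ be the invariant mean of the bounded function $a\mapsto\Theta(a,\bb)$. Both $\cB$ and $t$ are invariant under translations of $a$. Hence
\[
0\le Q(\bb)\le\|\bb\|^2/\eps\qquad\text{and}\qquad\sum_\lambda\mu(\lambda)\big(Q(\bb)+\|\bb\|^2\big)=0\quad\text{for all }\mu\in\cB .
\]
The space $\cB$ is the kernel of the linear map that sends $\mu$ to the traceless part of $\sigma(\mu)$ together with the differences $\mu_\y-\mu_\z$ for $\y\sim\z$. A linear functional vanishing on the kernel factors through this map. So there are a symmetric matrix $E$ with $\tr E=0$ and functions $\theta_\y:\R\to\R$, whose sum over each layer is zero, such that
\begin{equation}\label{eq:functional}
R(\bb):=Q(\bb)+\|\bb\|^2-\bb^\top E\bb=\sum_{\y\in Y}\theta_\y(\lambda(\y))\qquad\text{for all }\lambda=(a,\bb).
\end{equation}

\medskip\noindent\textbf{Step 2: its quadratic part.}
Taking a difference of \eqref{eq:functional} with respect to $\lambda$, in the direction of an affine function $\nu$ with $\nu(\z)=0$, removes the term with index $\z$. The linear part of such a $\nu$ is arbitrary. Doing this for every $\z\in Y$, we see that all $k$-fold differences of $R$ vanish. As $|R(\bb)|$ is at most a constant times $\|\bb\|^2$, (F3) gives $R(\bb)=\bb^\top D\bb$ for a symmetric matrix $D$. If $\ee_1,\dots,\ee_d$ is the standard basis, then
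\begin{equation}\label{eq:trace}
\tr D=\sum_iR(\ee_i)=\sum_iQ(\ee_i)+d>0 .
\end{equation}

Now fix $\y$ and remove only the terms with $\z\ne\y$. In each of these $k-1$ differences, the value $\nu(\y)$ is arbitrary. One more difference, in the direction of an arbitrary constant function, removes $R$. So all $k$-fold differences of $\theta_\y$ vanish. Let $\beta_\y$ be the symmetric $\Q$-bilinear part of $\theta_\y$ given by (F3). The forms $\beta_\y$ sum to zero over each layer. Substitute $\lambda=(0,s\bb)$ with $s\in\Q$ in \eqref{eq:functional}, compare the coefficients of $s^2$, and polarize. This gives
\begin{equation}\label{eq:bilinear}
\bb^\top D\bb'=\sum_{\y\in Y}\beta_\y\big(\langle\bb,\y\rangle,\langle\bb',\y\rangle\big)\qquad\text{for all }\bb,\bb'\in\R^d .
\end{equation}

\medskip\noindent\textbf{Step 3: the contradiction.}
The finitely many equalities $T(\y)=T(\z)$ for $\y\sim\z$ already hold in $\R\otimes_\K\R$ for some number field $\K\subset\A$. Let $(u_j)$ and $(v_j)$ be bases of $\K$ over $\Q$ that are dual under the trace form. Then
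\[
\sum_ju_jv_j=1,\qquad\sum_j\alpha u_j\otimes v_j=\sum_ju_j\otimes\alpha v_j\quad\text{in }\K\otimes_\Q\K\text{ for all }\alpha\in\K .
\]
The first identity holds because $\mathrm{Tr}(\alpha)=\sum_j\mathrm{Tr}(\alpha u_jv_j)$ for all $\alpha$, and the second because multiplication by $\alpha$ is self-adjoint. By the second identity, the rule $\beta'_\y(s\otimes s')=\sum_j\beta_\y(u_js,v_js')$ defines an additive map on $\R\otimes_\K\R$. Sum \eqref{eq:bilinear} over the pairs $\bb=u_j\ee_i$, $\bb'=v_j\ee_i$. We get
\[
\tr D=\sum_{\y\in Y}\beta'_\y\Big(\sum_iy_i\otimes y_i\Big)=0,
\]
since on each layer the argument is constant and the maps $\beta'_\y$ sum to zero. This contradicts \eqref{eq:trace}.

\medskip\noindent\textbf{Step 4: integer values.}
We now have a real $\mu\in\cB$ with $t_-(\mu)<\eps t(\mu)$. On a fixed finite support, being balanced is a system of linear equations with integer coefficients. So $\mu=\sum c_i\mu_i$ for some reals $c_i$ and integer-valued balanced weights $\mu_i$. Take rationals $c_i'<c_i$, and let $\mu_i'$ be the image of $\mu_i$ under the map $\lambda\mapsto\sqrt{c_i-c_i'}\,\lambda$. The weight $\mu'=\sum(c_i'\mu_i+\mu_i')$ is balanced and rational-valued, and $\sigma(\mu')=\sigma(\mu)$. Also,
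\[
t_-(\mu')\le t_-\Big(\sum c_i'\mu_i\Big)+\sum(c_i-c_i')\,t_-(\mu_i),
\]
and the right side tends to $t_-(\mu)$ as $c_i'\to c_i$. It remains to take $c_i'$ close to $c_i$ and clear denominators.
\end{proof}

We now remove the non-commutative errors one order at a time. The cancellation is modeled on Richardson extrapolation and on Suzuki's product formulas \cite{Suzuki}.

\begin{proof}[Proof of Lemma~\ref{balance}]
We prove the following statement by induction on $j\ge2$.
\begin{quote}
For every $\eta>0$ there is $g\in\Gamma$ such that $\sigma(g)$ is a positive multiple of $I$, $\delta(g)\le\eta\,t(g)$, and $g(\y)\equiv g(\z)$ modulo $\gamma_j\cF$ whenever $\y\sim\z$.
\end{quote}
For $j=2$, take $\mu$ from Lemma~\ref{commutative} and let $g=\prod g_\lambda^{\mu(\lambda)}$, with the negative powers written first.

Assume the statement for $j$, and let $g$ satisfy it with some $\eta\le1$. For an integer $m\ge2$, let $\varphi$ be the endomorphism of $\cF$ with $\varphi(\widehat a)=\widehat a^{\,m}$. By (F4), it acts on $\gamma_j\cF/\gamma_{j+1}\cF$ by raising to the power $M=m^j$. Extend $\varphi$ to $\Gamma$ by applying it to all values and multiplying the matrix by $m$. Then $\varphi(g_\lambda)=g_\lambda^m$. So $\varphi(P)\subseteq P$ and $|\varphi(g)|\le m|g|\le3m\,t(g)$. Let
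\[
g'=\varphi(g)^{-1}g^M .
\]
If $\y\sim\z$, then $g(\z)=g(\y)f$ with $f\in\gamma_j\cF$. Modulo $\gamma_{j+1}\cF$, both $f$ and $\varphi(f)$ are central, so
\[
g'(\z)\equiv g'(\y)\,\varphi(f)^{-1}f^M\equiv g'(\y).
\]
Further, $\sigma(g')=(M-m)\sigma(g)$. By \eqref{eq:triangle} and Lemma~\ref{powers},
\[
\frac{\delta(g')}{t(g')}\le\frac{K(3m+C+C_M\eta)}{m^j-m}.
\]
This can be made arbitrarily small by choosing first $m$ and then $\eta$. The induction is complete.

Take $g$ for $j=k$. Choose a representative of each layer, and let $\bar\y$ be the representative of the layer of $\y$. Define a balanced element $\kappa$ by $\kappa(\y)=g(\bar\y)$ and $\sigma(\kappa)=\sigma(g)$. Lemma~\ref{null} gives $|\kappa g^{-1}|=0$, so $\delta(\kappa)\le K\delta(g)\le K\eta\,t(\kappa)$ by \eqref{eq:triangle}.

Finally, for $s>0$, replacing each $\widehat a$ by $\widehat{sa}$ and multiplying matrices by $s^2$ is an automorphism of $\Gamma$. It sends $g_\lambda$ to $g_{s\lambda}$, so it preserves $P$ and the ratio $\delta/t$. We may therefore rescale so that $\sigma(\kappa)=\rho I$. Then $\delta(\kappa)<\eps$ if $\eta$ is small enough.
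\end{proof}

\section{Proof of Theorem~\ref{layered}}\label{sec:layered}

We first prove the theorem for colorings of the free group.

\begin{Lemma}\label{group}
For every coloring $c:\cF\to[r]$ there is $W\in P$ such that $\sigma(W)=I$ and $c(W(\y))=c(W(\z))$ whenever $\y\sim\z$.
\end{Lemma}

The idea is to absorb the small negative part of $\kappa$ into the variable letters of a Hales--Jewett line. We cannot control the number of these letters, and each of them changes the scale. We compensate by arranging that each variable position also switches off one copy of $\kappa$.

\begin{proof}
Let $N$ be given by (F1) for the alphabet $Y$ and $r^k$ colors. By the Balancing Lemma, there are a balanced $\kappa$ and $A\in P$ with
\[
\sigma(\kappa)=N^{-1}I,\qquad A\kappa\in P,\qquad t(A)\le K^{-k^N}N^{-2}.
\]

\medskip\noindent\textbf{Step 1: absorbers.}
We claim that for every set $H$ of at most $k^N$ constants there is $V\in P$ with $\sigma(V)=N^{-2}I$ and $Vh\kappa\in P$ for all $h\in H$. Each $Ah^{-1}$ is positive and has cost $t(A)$. Repeated use of Lemma~\ref{multiple} gives an element $V'$ that lies in $PAh^{-1}$ for all $h\in H$ and has $t(V')\le K^{|H|}t(A)\le N^{-2}$. The matrix $N^{-2}I-\sigma(V')$ is positive semidefinite, so it is a sum of matrices $\bb\bb^\top$. Multiplying $V'$ on the left by the corresponding elements $g_{(0,\bb)}$ gives $V$.

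Using the claim, choose $V_N,V_{N-1},\dots,V_1\in P$, in this order, such that $\sigma(V_i)=N^{-2}I$ and
\begin{equation}\label{eq:absorb}
V_i\cdot V_{i+1}(\y_{i+1})\cdots V_N(\y_N)\,\kappa(\y)^{-1}\cdot\kappa\in P\qquad\text{for all }\y_{i+1},\dots,\y_N,\y\in Y .
\end{equation}
Here all factors between $V_i$ and the last $\kappa$ are constants.

\medskip\noindent\textbf{Step 2: a line.}
For $\omega=(\y_1,\dots,\y_N)\in Y^N$ and $\z\in Y$, let
\[
w(\omega,\z)=\prod_{j=1}^N\Big(V_1(\y_1)\cdots V_N(\y_N)\,\kappa(\y_j)^{-1}\kappa(\z)\Big)\in\cF .
\]
Color $\omega$ by the tuple $(c(w(\omega,\z)))_{\z\in Y}$. By (F1), there is a monochromatic line $\omega(\z)$, $\z\in Y$. Let $J$ be its set of variable positions, and let $\y_i$, $i\notin J$, be its fixed letters. For $\y\sim\z$ we have
\begin{equation}\label{eq:colors}
c\big(w(\omega(\y),\y)\big)=c\big(w(\omega(\z),\y)\big)=c\big(w(\omega(\z),\z)\big).
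\end{equation}
The first equality holds because the line is monochromatic, and the second because $\kappa(\y)=\kappa(\z)$.

\medskip\noindent\textbf{Step 3: the positive element.}
Let $B=B_1\cdots B_N$, where $B_i=V_i$ for $i\in J$, and $B_i$ is the constant $V_i(\y_i)$ for $i\notin J$. Let $W=W_1\cdots W_N$, where
\[
W_j=\begin{cases}B,&\text{if }j\in J,\\ B\,\kappa(\y_j)^{-1}\kappa,&\text{if }j\notin J.\end{cases}
\]
Then $W(\z)=w(\omega(\z),\z)$ for all $\z\in Y$, so the colors are as required by \eqref{eq:colors}. Each $W_j$ is positive: this is clear for $j\in J$, and follows from \eqref{eq:absorb} with $i=\max J$ otherwise. Finally,
\[
\sigma(W)=N\cdot\frac{|J|}{N^2}\,I+(N-|J|)\cdot\frac1N\,I=I.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{layered}]
Suppose that for every $n$ some $r$-coloring of $\R^n$ admits no embedding as required. Together these colorings give a coloring $c$ of the semigroup $S=\bigcup_{n\ge1}\R^n$ of words over $\R$, under concatenation. Extend $c$ to $\beta S$ and take $p$ as in (F2). Regarding each $a\in\R$ as a one-letter word, define a homomorphism $\pi$ from $\cF$ to the group $p(\beta S)p$ by
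\[
\pi(\widehat a)=(p\,a\,p)(p\,0\,p)^{-1}.
\]
This formula also holds for $a=0$.

Apply Lemma~\ref{group} to $c\circ\pi$. The resulting $W$ is a product of constants and elements $g_{\lambda_1},\dots,g_{\lambda_s}$ with $\sum\bb_i\bb_i^\top=I$. So there are $q_0,\dots,q_s\in\beta S$, independent of $\y$, such that
\[
\pi(W(\y))=q_0\,\lambda_1(\y)\,q_1\cdots\lambda_s(\y)\,q_s\qquad\text{for all }\y\in Y .
\]
We replace $q_0,\dots,q_s$, in this order, by words $w_0,\dots,w_s\in S$ without changing the color of any of these $k$ products. When we reach $q_i$, everything to its left is already a word. By (F2), the $k$ colors are then locally constant functions of $q_i$, and a suitable $w_i$ exists because $S$ is dense.

The map $\y\mapsto w_0\lambda_1(\y)w_1\cdots\lambda_s(\y)w_s$ sends $Y$ into a single space $\R^n$. It is isometric since $\sum\bb_i\bb_i^\top=I$, and it makes each layer monochromatic. This is a contradiction.
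\end{proof}

\section{Proofs of Theorems~\ref{spherical} and~\ref{exact}}\label{sec:proofs}

\begin{proof}[Proof of Corollary~\ref{tensor} and Theorem~\ref{spherical}]
The ``if'' parts are trivial. Assume that every $\R^n$ has a coloring that avoids $(X_1,\dots,X_r)$.

Appending zero coordinates changes neither $T(\x)$ nor $\|\x\|$. So, by compactness, it is enough to find $F$, respectively $f$, that works on a given finite set $Y\subset\R^d$. Apply Theorem~\ref{layered} to $Y$ and an avoiding coloring of $\R^n$, and pull the coloring back to $Y$. The result avoids $(X_1,\dots,X_r)$ and depends only on $T$. This proves Corollary~\ref{tensor}.

For Theorem~\ref{spherical}, consider the following equations in unknown points $\y'$, $\y\in Y$:
\[
\|\y'\|^2=\|\z'\|^2\ \text{ if }\|\y\|=\|\z\|,\qquad\|\y'-\z'\|^2=\|\y-\z\|^2\ \text{ if }\|\y-\z\|\in\A .
\]
They have coefficients in $\A$ and a real solution. Since $\A$ is a real closed field, Tarski's transfer principle gives a solution with all $\y'\in\A^d$. Apply Theorem~\ref{layered} to the set of points $\y'$ and an avoiding coloring, and give $\y$ the color of the image of $\y'$. This color depends only on $\|\y\|$. The map $\y\mapsto\y'$ is isometric on every copy of $X_i$ in $Y$, so the coloring of $Y$ avoids $(X_1,\dots,X_r)$.
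\end{proof}

\begin{proof}[Proof of Theorem~\ref{exact}]
In both parts it is enough to prove the positive statement for one $n$, since it then holds in all larger dimensions.

(1) By Theorem~\ref{spherical}, we need to rule out a red/blue coloring $f(\|\x\|^2)$ with no red $\ell_4$ and no blue $\ell_6$. Let $a\ge1$ be an integer. For $j\in\Z$, the points $(j,\sqrt a)$ have squared norms $a+j^2$, and the points $(j+1/2,\sqrt{a-1/4})$ have squared norms $a+j^2+j$. So $f$ has no red $\{a,a+1,a+4\}$, no red $\{a,a+2\}$, and no blue $\{a,a+2,a+6\}$.

If $a$ and $a+2$ are blue, then $a+6$ is red, and so $a+4$ and $a+8$ are blue. Then $\{a+2,a+4,a+8\}$ is blue, which is impossible. Hence $f(a+2)\ne f(a)$ for all $a\ge1$. So $f$ repeats the pattern red, red, blue, blue on the positive integers, and it has a red $\{a,a+1,a+4\}$, a contradiction. Together with \eqref{eq:classical}, this also gives the value of $\chi(\R^n,\ell_4)$.

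(2) We claim that for every $3$-coloring $f$ of $\Q$ there are arbitrarily large $s_0,s_1,s_2$ of one color with
\begin{equation}\label{eq:triple}
s_0-2s_1+s_2=2\qquad\text{and}\qquad|s_1-s_0|\le3 .
\end{equation}
Suppose not. The triples $(a+1,a,a+1)$ and $(a,a,a+2)$ show that $a,a+1,a+2$ have distinct colors for all large $a$. So, for large integers $m$, the color $f(m/3)$ depends only on $m$ modulo $9$, and each color class consists of three residues $m_0,m_1,m_2$ with $m_j\equiv j\pmod3$. As $j$ varies, $m_0+m_1+m_2-3m_j$ takes each of the values $0,3,6$ modulo $9$. Choose $j$ for which it is $6$. Lifting the residues to suitable large integers and dividing by $3$, we obtain \eqref{eq:triple}, with $s_1$ coming from $m_j$. This proves the claim.

After scaling, $X=\{0,\uu,\vv,\uu+\vv\}$ with $\langle\uu,\vv\rangle=1$, where $\uu=\vv$ if $X=\ell_3$. In any copy of $X$, the squared norms of the four listed points satisfy $s_{00}-s_{10}-s_{01}+s_{11}=2$. If their integer parts were congruent modulo $4$, the left side would lie in $4\Z+(-2,2)$. So the coloring $\lfloor\|\x\|^2\rfloor\bmod4$ from \cite{EGMRSS} gives $\chi(\R^n,X)\le4$.

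Suppose that three colors suffice in every dimension, and let $F$ be given by Corollary~\ref{tensor}. Choose $\uu',\vv'\in\A^2\times\{0\}$ with $\langle\uu',\vv'\rangle=1$, $\|\uu'\|\le\|\uu\|$, and $\|\vv'\|\le\|\vv\|$. For $\ell_3$, take $\uu'=\vv'$. For a parallelogram, take them linearly independent, which is possible since $\|\uu\|\|\vv\|>1$. Let $4\alpha^2=\|\uu\|^2-\|\uu'\|^2$ and $4\beta^2=\|\vv\|^2-\|\vv'\|^2$. For every $\x\in\A^3$, the points
\[
\big(\x+i\uu'+j\vv',\ (-1)^i\alpha,\ (-1)^j\beta\big)\in\R^5,\qquad i,j\in\{0,1\},
\]
form a copy of $X$. Their colors are $f(\|\x+i\uu'+j\vv'\|^2)$, where $f(s)=F(s\otimes1+\alpha\otimes\alpha+\beta\otimes\beta)$.

Take large $s_0,s_1,s_2$ as in the claim. Choose the first two coordinates of $\x$ so that
\[
2\langle\x,\uu'\rangle+\|\uu'\|^2=2\langle\x,\vv'\rangle+\|\vv'\|^2=s_1-s_0 .
\]
They can be taken algebraic and bounded independently of $s_0$. Then choose the third coordinate so that $\|\x\|^2=s_0$. The four numbers $\|\x+i\uu'+j\vv'\|^2$ are now $s_0,s_1,s_1,s_2$. So this copy of $X$ is monochromatic, a contradiction.
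\end{proof}

\section{Concluding remarks and open questions}\label{sec:conclusions}

We have shown that, for configurations with algebraic distances, spherical colorings decide every Euclidean Ramsey question in sufficiently high dimension. Theorem~\ref{layered} also bounds the number of colors on a copy. Suppose that $X\subset\A^d$ lies on $m$ concentric spheres. The center satisfies linear equations over $\A$, so we may take it algebraic and move it to the origin. Then, for any $r$ and large $n$, every $r$-coloring of $\R^n$ has a copy of $X$ with at most $m$ colors. The condition on concentric spheres was shown to be necessary for this in \cite{EGMRSS}.

By \eqref{eq:classical} and Theorem~\ref{exact}, the limit of $\chi(\R^n,\ell_m)$ is $4$ for $m=3$, is $3$ for $m=4$, and is $2$ for $m\ge6$. We were not able to decide whether it is $2$ or $3$ for $m=5$. By Theorem~\ref{spherical} and compactness, it is $3$ exactly if the following question has a positive answer.

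\begin{Question}
Does every $2$-coloring of $\R$ have a monochromatic set of the form $\{a+bj+j^2: j=0,1,2,3,4\}$?
\end{Question}

Integer values of $a$ and $b$ are not enough. Such a set then covers three consecutive residues modulo $5$, so one can color the residues $0$ and $2$ red and the others blue.

Our proof uses the Hales--Jewett theorem and several non-constructive arguments, and it gives no explicit dimension.

\begin{Question}
How large must $n$ be in Theorem~\ref{layered} for $Y=\{0,1,\dots,m\}^d$?
\end{Question}

Finally, Lemma~\ref{null} relies on arbitrarily small changes of a coordinate. For this reason, our argument does not apply to Cartesian powers of a fixed finite graph, the setting of \cite{AAS}, or to the block sets conjecture of Leader, Russell, and Walters \cite{LRW}.

\begin{thebibliography}{99}

\bibitem{AAS} N. Alm\'asi, M. Axenovich, and A. Sagdeev, Vertex-Ramsey theorems for Cartesian powers of graphs, arXiv:2608.07102.

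\bibitem{ALS} M. Axenovich, D. Liu, and A. Sagdeev, Ramsey problems for graphs in Euclidean spaces and Cartesian powers, arXiv:2512.15516.

\bibitem{CW} D. Conlon and Y.-H. Wu, More on lines in Euclidean Ramsey theory, \emph{C. R. Math. Acad. Sci. Paris} 361 (2023), 897--901.

\bibitem{CMY1} G. Currier, K. Moore, and C. H. Yip, Any two-coloring of the plane contains monochromatic 3-term arithmetic progressions, \emph{Combinatorica} 44 (2024), 1367--1380.

\bibitem{CMY2} G. Currier, K. Moore, and C. H. Yip, Avoiding short progressions in Euclidean Ramsey theory, arXiv preprint, 2024.

\bibitem{EGMRSS} P. Erd\H os, R. L. Graham, P. Montgomery, B. L. Rothschild, J. Spencer, and E. G. Straus, Euclidean Ramsey theorems I, \emph{J. Combin. Theory Ser. A} 14 (1973), 341--363.

\bibitem{FR} P. Frankl and V. R\"odl, A partition property of simplices in Euclidean space, \emph{J. Amer. Math. Soc.} 3 (1990), 1--7.

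\bibitem{FT} J. F\"uhrer and G. T\'oth, Progressions in Euclidean Ramsey theory, \emph{European J. Combin.} 125 (2025).

\bibitem{HJ} A. W. Hales and R. I. Jewett, Regularity and positional games, \emph{Trans. Amer. Math. Soc.} 106 (1963), 222--229.

\bibitem{HS} N. Hindman and D. Strauss, \emph{Algebra in the Stone--\v Cech Compactification}, 2nd ed., de Gruyter, 2012.

\bibitem{HHL} R. Hoff, G. Hu, and Y. Liu, Euclidean Ramsey theory for lines and finite configurations, arXiv:2611.14131.

\bibitem{Kriz} I. K\v r\'i\v z, Permutation groups in Euclidean Ramsey theory, \emph{Proc. Amer. Math. Soc.} 112 (1991), 899--907.

\bibitem{Kuczma} M. Kuczma, \emph{An Introduction to the Theory of Functional Equations and Inequalities}, 2nd ed., Birkh\"auser, 2009.

\bibitem{LRW} I. Leader, P. A. Russell, and M. Walters, Transitive sets in Euclidean Ramsey theory, \emph{J. Combin. Theory Ser. A} 119 (2012), 382--396.

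\bibitem{Malcev} A. I. Mal'cev, Nilpotent semigroups, \emph{Uchen. Zap. Ivanov. Gos. Ped. Inst.} 4 (1953), 107--111.

\bibitem{OAI} OpenAI, preprint on the characterization of Euclidean Ramsey sets, 2026, as reported in \cite[Section~1.4]{ALS}.

\bibitem{Robinson} D. J. S. Robinson, \emph{A Course in the Theory of Groups}, 2nd ed., Springer, 1996.

\bibitem{Suzuki} M. Suzuki, Fractal decomposition of exponential operators with applications to many-body theories and Monte Carlo simulations, \emph{Phys. Lett. A} 146 (1990), 319--323.

\end{thebibliography}
\end{document}
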